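# Exact asymptotics in the slow regime of biased random walks on trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the randomly biased walk on a Galton–Watson tree in the slow regime. The probability of reaching generation $n$ during one excursion was known there only up to a factor $e^{o(n^{1/3})}$. We find its exact asymptotics, quenched and annealed. We deduce limit laws for hitting times, Gumbel fluctuations for the maximal displacement and, in the null recurrent case, a Yaglom theorem for local times. The same proof shows that the consistent maximal displacement of a non-lattice branching random walk converges in law after centring. It also gives the exact survival probability of a critical branching random walk with absorption.

## 1. Introduction

### 1.1 Setting

Let $A=(A_1,\dots,A_N)$ be a random finite sequence of positive numbers. Let $(V(u))_{u\in\mathbb T}$ be the branching random walk with root $e$ and $V(e)=0$, in which the displacements of the children of each vertex form an independent copy of $(-\log A_i)_i$. Write $|u|$ for the generation of $u$ and $u_j$ for its ancestor in generation $j$.

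Add a parent $e^*$ to the root, and give conductance $e^{-V(u)}$ to the edge between $u$ and its parent. Let $(X_t)$ be the random walk on this network, started at $e$. We write $\mathbf P$ for the law of the environment, $P^{\mathcal E}$ for the quenched law and $\mathbb P$ for the annealed law. A star denotes conditioning on $\mathbb T$ being infinite.

The central quantity is
$$\beta_n=P^{\mathcal E}(X\text{ reaches generation }n\text{ before }e^*),$$
which is the effective conductance between $e^*$ and generation $n$. We also consider
$$X_t^*=\max_{s\le t}|X_s|,\qquad T_n=\inf\{t:|X_t|=n\},\qquad M_n=\min_{|u|=n}\ \max_{0\le j\le n}V(u_j).$$
The variable $M_n$ is called the consistent maximal displacement.

Put $\psi(t)=\log\mathbf E\sum_iA_i^t$. The transition between recurrence and transience occurs at $\inf_{[0,1]}\psi=0$ [LP]. At the transition the walk is diffusive or subdiffusive if $\psi'(1)<0$. It is *slow* if $\psi(\theta)=\psi'(\theta)=0$ for some $\theta\in(0,1]$. The slow walk is null recurrent for $\theta=1$ and positive recurrent for $\theta<1$.

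We assume throughout:

- **(H1)** $\mathbf EN>1$, and $\psi(\theta)=\psi'(\theta)=0$ for some $\theta>0$.
- **(H2)** $\mathbf E\big[\big(\sum_i(A_i^{\theta-\delta}+A_i^{\theta+\delta})\big)^{1+\delta}\big]<\infty$ for some $\delta\in(0,\theta\wedge1)$.
- **(H3)** There is no $r>0$ such that almost surely all $\log A_i$ lie in $r\mathbb Z$.

Put $\sigma^2=\psi''(\theta)>0$ and
$$a_0=\Big(\frac{3\pi^2\sigma^2}{2\theta}\Big)^{1/3},\qquad a=\begin{cases}a_0&\text{if }\theta<1,\\ (3\pi^2\sigma^2/8)^{1/3}&\text{if }\theta=1.\end{cases}$$
Let $D=\lim_n\sum_{|u|=n}V(u)e^{-\theta V(u)}$ be the limit of the derivative martingale.

For $\theta\le1$, Hölder's inequality shows that (H2) follows from the usual assumption on slow walks:
$$\mathbf EN^{1+\varepsilon}+\mathbf E\sum_i(A_i^{-\varepsilon}+A_i^{1+\varepsilon})<\infty\quad\text{for some }\varepsilon>0.\tag{1}$$

### 1.2 Previous results

In the (sub)diffusive regime, Rousselin [Rou] found the order of $\beta_n$. Kagan [Ka] obtained an exact equivalent, together with limit theorems for the local time in generation $n$, including one of Yaglom type.

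In the slow regime, Hu and Shi [HS1] showed that $X_t^*$ has order $(\log t)^3$. The sharpest result is due to Faraud, Hu and Shi [FHS]: under (1), almost surely on survival,
$$\log\beta_n\sim-an^{1/3},\qquad X_t^*\sim a^{-3}(\log t)^3,\qquad M_n\sim a_0n^{1/3}.\tag{2}$$
The third relation was found independently by Fang and Zeitouni [FZ], and Mallein [Ma] gave optimal conditions for it. To our knowledge, no second-order term was known in any of the three relations. In particular, tightness of $M_n-a_0n^{1/3}$ was open.

More is known about the analogue of $M_n$ for branching Brownian motion. After work of Kesten [Ke], Berestycki, Berestycki and Schweinsberg [BBS] and Roberts [Rob], Maillard and Schweinsberg [MS] proved convergence in law. They also proved the exact survival asymptotics predicted by Derrida and Simon [DS].

### 1.3 New results

Let $\mathbf e$ be a standard exponential variable, so that $\mathcal G=-\log\mathbf e$ is Gumbel. Let $\mathcal S_\theta$ have Laplace transform $e^{-t^\theta}$. Both are independent of the environment.

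**Theorem 1 (conductance).** *Let $\theta\le1$. There is a constant $K\in(0,\infty)$, given by (18), with the following properties.*

*(a) If $\theta=1$, then*
$$e^{an^{1/3}}\beta_n\to KD\ \text{ in probability},\qquad \mathbf E\beta_n\sim\frac{2aK}{\pi}\,n^{1/3}e^{-an^{1/3}}.$$

*(b) If $\theta<1$, then $e^{an^{1/3}}\beta_n\Rightarrow(KD)^{1/\theta}\mathcal S_\theta$, jointly with the environment. Moreover $e^{\theta an^{1/3}}\mathbf E\beta_n$ converges to a limit in $(0,\infty)$.*

**Theorem 2 (hitting times and maximal displacement).** *The following limits hold under $\mathbb P^*$.*

*(a) If $\theta=1$ and (1) holds, then*
$$\frac{T_n}{an^{1/3}e^{an^{1/3}}}\Rightarrow\frac{4\mathbf e}{\sigma^2K},\qquad a(X_t^*)^{1/3}-\log t+\log\log t\Rightarrow\mathcal G+\log\frac{\sigma^2K}{4}.$$
*The quenched laws converge to the same limits in $\mathbf P^*$-probability.*

*(b) If $\theta<1$, then $\Sigma=\sum_{u\in\mathbb T}e^{-V(u)}$ is finite, and*
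$$\frac{T_n}{e^{an^{1/3}}}\Rightarrow2\Sigma\Big(\frac{\mathbf e}{KD}\Big)^{1/\theta},\qquad a(X_t^*)^{1/3}-\log t\Rightarrow\frac{\mathcal G+\log(KD)}{\theta}-\log(2\Sigma).$$

**Theorem 3 (Yaglom limit).** *Let $\theta=1$, and let $\mathscr L_n$ be the number of visits to generation $n$ before the walk hits $e^*$. Conditionally on $\mathscr L_n>0$,*
$$\frac{(\log\mathscr L_n)^3}{3a^2n^{2/3}}\Rightarrow\mathbf e.$$
*This holds under $\mathbb P$, and under $P^{\mathcal E}$ in $\mathbf P^*$-probability.*

**Theorem 4 (branching random walk).** *For any $\theta>0$ there is $K'\in(0,\infty)$ such that*
$$\mathbf P(M_n\ge a_0n^{1/3}+x)\to\mathbf E\exp(-K'e^{\theta x}D)\qquad(x\in\mathbb R),$$
$$\mathbf P(M_n\le x)\sim K'\,\mathcal R(x)\,e^{\theta(x-a_0n^{1/3})}\qquad(x\ge0),$$
*where $\mathcal R$ is the renewal function defined in (F3) below.*

The last probability is the probability that the branching random walk killed above level $x$ survives for $n$ generations.

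Theorem 2(b) covers critical linearly edge-reinforced random walk on a regular tree. By [Pe], this walk is the annealed walk in a Dirichlet environment, for which $\theta=1/4$.

### 1.4 Inputs and method

Besides classical analysis, we use four facts. We do not use (2).

**(F1)** There is a centred random walk $(S_j)$ with variance $\sigma^2$ such that, for $\Phi\ge0$,
$$\mathbf E\sum_{|u|=k}e^{-\theta V(u)}\Phi(V(u_1),\dots,V(u_k))=\mathbf E\,\Phi(S_1,\dots,S_k).$$
This is the many-to-one formula.

**(F2)** Almost surely $W_k=\sum_{|u|=k}e^{-\theta V(u)}\to0$. The limit $D$ exists, is finite, and is positive exactly on survival [Bi, BK1, Aï]. Consequently $D=\sum_{|u|=k}e^{-\theta V(u)}D^{(u)}$, where the superscript refers to the subtree at $u$.

**(F3)** Let $0=H_0<H_1<\cdots$ be the strict ascending ladder heights of $S$, and put $\mathcal R(x)=\mathbf E[H_1]\sum_{j\ge0}\mathbf P(H_j\le x)$. Then $\mathcal R(x)\sim x$ as $x\to\infty$, and $\mathcal R(x)=\mathbf E\mathcal R(x-S_1)$ for $x\ge0$. Also $\sum_k\mathbf E[e^{-cS_k};\min_{j\le k}S_j\ge-y]<\infty$ for all $c,y>0$. See [Aï].

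**(F4)** If $\theta=1$ and (1) holds, the number of visits to $e$ by time $t$, multiplied by $(\log t)/t$, converges in $\mathbb P^*$-probability to $\sigma^2(1+\sum_{|u|=1}e^{-V(u)})/(4D)$ [HS2, Proposition 2.4]. We use this only for Theorem 2(a).

The proof treats $\beta_n$ and $e^{-M_n}$ together. A tilted tail of either variable evolves like the density of $S$, apart from two source terms. One is localised near $0$, and the other near a moving point $\ell_n$ that we call the front. We identify the profile between these points and the leading order of each source. Testing against a sine that vanishes at $0$ and $an^{1/3}$ then gives a contracting recursion for $\ell_n-an^{1/3}$. No rate of convergence is needed for the profile or the sources, which is why a general step law can be handled.

Several ingredients have precedents. The sine test function comes from [Ke, BBS, MS]. Transform identities were used to locate Fisher–KPP fronts in [BBD]. Section 5 adapts the Poisson-equation and fixed-point arguments of [DL, BK2, Bu]. The comparison in the proof of Theorem 3 follows an idea of Slack [Sl], also used in [Ka].

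## 2. The recursion

We consider two models:

- **(S)** $\oplus=+$ and $f(y)=y/(1+y)$, with $\theta\le1$;
- **(M)** $\oplus=\max$ and $f(y)=y\wedge1$, with any $\theta>0$.

With an empty $\oplus$ equal to $0$, define
$$Y_0=1,\qquad Z_n=\bigoplus_iA_iY_n^{(i)},\qquad Y_{n+1}=f(Z_n).\tag{3}$$
In (S), the series and parallel laws give $Y_n=\beta_n$. In (M), $Y_n=e^{-M_n}$. In both models $Y_n$ and $Z_n$ are nonincreasing in $n$, and $Y_n^\theta\le W_n\to0$.

Set $\nu=1$ in model (S) with $\theta=1$, and $\nu=0$ in all other cases. Put
$$\xi_j=(j-\nu/2)\pi\quad(j\ge1),\qquad\xi=\xi_1,\qquad\lambda=\sigma^2\xi^2/2,\qquad a=(3\lambda/\theta)^{1/3}.$$
This $a$ agrees with the earlier one in (S), and equals $a_0$ in (M).

Fix $\eta\in(0,1/4)$ with $2\eta<\delta$ and $(\theta-\eta)(1+\delta)\ge\theta+2\eta$. If $\theta<1$, require also $\theta+2\eta<1$. Constants $c,C$ do not depend on $n$, and all estimates are for large $n$.

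Let
$$G_n(r)=\mathbf P(rY_n>1),\qquad h_n(x)=\theta e^{-\theta x}G_n(e^x).$$
The function $h_n$ vanishes on $(-\infty,0]$ and is nonincreasing in $n$. With $0^s=0$, put
$$m_n(z)=\mathbf EY_n^{\theta-z}=(1-z/\theta)\int e^{zx}h_n(x)\,dx,\qquad U_n=m_n(0).$$
Let $\Lambda(z)=\mathbf E\sum_iA_i^{\theta-z}=\mathbf Ee^{zS_1}$. For complex $|z|\le\eta/2$, (3) gives
$$m_{n+1}(z)=\Lambda(z)m_n(z)-B_n(z)-F_n(z),\tag{4}$$
where
$$B_n(z)=\mathbf E\big[Z_n^{\theta-z}-f(Z_n)^{\theta-z}\big],\qquad F_n(z)=\mathbf E\Big[\sum_i(A_iY_n^{(i)})^{\theta-z}-Z_n^{\theta-z}\Big].$$

We will use the kernel $J(y)=\mathbf E(S_1-y)_+-(-y)_+$. It is continuous and satisfies $0\le J(y)\le Ce^{-\delta|y|}$, $J(0)>0$ and $\int J=\sigma^2/2$. Its Fourier transform $(1-\Lambda(i\omega))/\omega^2$ never vanishes, by (H3). If $0\le u(x)\le Ce^{\eta|x|}$ and $e^{\theta x}u(x)$ is nondecreasing, then
$$(J*u)''=\mathbf Eu(\cdot-S_1)-u,\qquad J*u\ge cu.\tag{5}$$
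The identity holds in the sense of distributions. The inequality holds because $u(x-y)\ge e^{\theta y}u(x)$ for $y\le0$.

## 3. A priori estimates

**Lemma 1.** *There are $x_0>0$ and $L_n\to\infty$ such that $h_n(L_n)\asymp e^{-\theta L_n}$ and*
$$h_n(y)\le Ce^{\eta|x-y|}h_n(x)\qquad(x_0\le x\le L_n,\ y\in\mathbb R).\tag{6}$$
*In particular,*
$$G_n(e^y)\le Ce^{(\theta-\eta)(y-L_n)}\qquad(y\in\mathbb R).\tag{7}$$

*Proof.* In both models $1/Y_{n+1}\le1+1/(A_iY_n^{(i)})$. Hence, for $|u|=k$,
$$1/Y_{n+k}\le\sum_{j<k}e^{V(u_j)}+e^{V(u)}/Y_n^{(u)}.$$

For $v=\pm\sqrt k$, let $\mathcal N_v$ count the vertices with $|u|=k$, $V(u)\le v-1$ and $\sum_{j<k}e^{V(u_j)}\le r_0$. As $r_0\to\infty$, $\mathbf E\mathcal N_v$ increases to
$$\mathbf E[e^{\theta S_k};S_k\le v-1]\ge e^{\theta v-\eta\sqrt k/2}\,\mathbf P\Big(v-\frac{\eta\sqrt k}{2\theta}\le S_k\le v-1\Big).$$
By the central limit theorem, the last probability has a positive limit as $k\to\infty$. We can therefore fix $k$ and $r_0\geq1$ so that $\mathbf E\mathcal N_v>e^{\theta v-\eta|v|}$ for both signs. Then there is $q>0$, smaller than the survival probability of $\mathbb T$, such that
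$$\mathbf E[1-(1-p)^{\mathcal N_v}]\ge e^{\theta v-\eta|v|}(p\wedge q)\qquad(0\le p\le1).$$

Put $x_0=\log(2r_0)+\sqrt k$, and let $x\ge x_0$. If some counted vertex has $1/Y_n^{(u)}<e^x$, then $1/Y_{n+k}<e^{x+v}$. Thus
$$G_n(e^{x+v})\ge G_{n+k}(e^{x+v})\ge e^{\theta v-\eta|v|}\big(G_n(e^x)\wedge q\big).\tag{8}$$

Let $L_n=\sup\{x:G_n(e^x)\le q\}$. It is finite by the choice of $q$, and it tends to infinity because $Y_n\to0$. By left continuity, $G_n(e^x)\le q$ for all $x\le L_n$.

For $x_0\le y\le x\le L_n$, iterate (8) with $v>0$, starting at $y$. For $y>x\geq x_0$, iterate it with $v<0$, ending at $x$, and use $p\wedge q\ge qp$. Monotonicity of $G_n$ handles the rounding and the case $y<x_0$. This proves (6).

Since $G_n(e^{L_n+1})>q$, (6) gives $h_n(L_n)\asymp e^{-\theta L_n}$. Finally, (7) is trivial for $y\ge L_n$, and otherwise follows from (6) with $x=L_n$. ∎

Define
$$\Delta_n=B_n(0),\qquad\kappa_n(x)=\Delta_n^{-1}\,\theta e^{-\theta x}\,\mathbf P\big(f(Z_n)\le e^{-x}<Z_n\big).$$

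**Lemma 2.** *The sequence $\Delta_n$ is nonincreasing, and $\Delta_n\asymp h_n(x_0)$. The function $\kappa_n$ is a probability density with $\int e^{2\eta|x|}\kappa_n\le C$. Uniformly in $n$,*
$$B_n(z)=\Delta_n\big(1+b_nz+O(z^2)\big),\qquad b_n=\int x\kappa_n(x)\,dx-1/\theta.\tag{9}$$
*Moreover $\mathbf E[Z_n^{\theta+2\eta}\mid A]\le C\Delta_n\Omega$, for an integrable function $\Omega$ of $A$.*

*Proof.* The function $y^\theta-f(y)^\theta=y^\theta(1-(f(y)/y)^\theta)$ is nondecreasing, so $\Delta_n$ is nonincreasing.

Since $S_1$ is centred and nondegenerate, $p=\mathbf P(\max_iA_i\ge r)>0$ for some $r>1$. Put $y_0=re^{-x_0}$ and $y_{j+1}=rf(y_j)$. Then $\mathbf P(Z_{n+j}\ge y_j)\ge p^{j+1}G_n(e^{x_0})$. In both models $f(y_j)<y_j$ for some fixed $j$. Hence $\Delta_n\ge\Delta_{n+j}\ge ch_n(x_0)$.

By Fubini's theorem, $B_n(z)=(1-z/\theta)\Delta_n\int e^{zx}\kappa_n$. Let $s=\theta+2\eta$. For $y>0$,
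$$\int_{f(y)}^yt^{\theta-1}(t^{2\eta}+t^{-2\eta})\,dt\le Cy^s.$$
For $y\ge1$ this uses $f(y)\ge1/2$. For $y<1$ it uses $f(y)\ge y/2$, $y-f(y)\le y^2$ and $4\eta<1$. It follows that $\Delta_n\int e^{2\eta|x|}\kappa_n\le C\,\mathbf EZ_n^s$.

Next, $\mathbf E[Z_n^s\mid A]\le\Omega\,\mathbf EY_n^s$. If $\nu=0$ this holds with $\Omega=\sum A_i^s$, by subadditivity. If $\nu=1$ it holds with $\Omega=(\sum A_i)^s$, by Minkowski's inequality. Finally, (6) gives
$$\mathbf EY_n^s=\frac s\theta\int e^{-2\eta x}h_n(x)\,dx\le Ch_n(x_0).$$
All the assertions follow. ∎

To describe $F_n$, put
$$(\varphi(y),\gamma(s))=\begin{cases}(1-e^{-y},\ s/\Gamma(1-s))&\text{in (S)},\\ (\mathbf 1_{y>1},\ s)&\text{in (M)}.\end{cases}$$
Then $\gamma(\theta-z)=\gamma_0z^\nu(1+\gamma_1z+O(z^2))$, with $\gamma_0>0$ and $\gamma_1$ real. We have $\gamma_0=1$ if $\nu=1$, and $\gamma_0=\theta$ in (M).

For $p_i\in[0,1]$, let $\Psi(p)=\sum p_i-1+\prod(1-p_i)$. This is the mean of $(\text{number of successes}-1)_+$ in independent trials with probabilities $p_i$. So $\Psi$ is nondecreasing and $0\le\Psi(p)\le(\sum p_i)\wedge(\sum p_i)^2$. If there are at least two trials, then $\Psi(p)\ge p_1p_2$. Define
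$$w_n(t)=\mathbf E\varphi(tY_n),\qquad R_n(t)=\mathbf E\,\Psi\big((w_n(tA_i))_i\big),$$
$$\phi_n=e^{-\theta\ell_n}=\gamma_0\int e^{-\theta x}R_n(e^x)\,dx,\qquad\rho_n(y)=\gamma_0e^{-\theta y}R_n(e^{\ell_n+y}).$$
The second line defines the position $\ell_n$ of the front.

**Lemma 3.** *The sequence $\ell_n$ is nondecreasing, and $\ell_n=L_n+O(1)$. The function $\rho_n$ is a probability density with $\rho_n(y)\le Ce^{-\eta|y|}$. Uniformly in $n$,*
$$F_n(z)=\phi_nz^\nu e^{z\ell_n}\big(1+b_n'z+O(z^2)\big),\qquad b_n'=\int y\rho_n(y)\,dy+\gamma_1.\tag{10}$$

*Proof.* In (M) we have $w_n=G_n$, and in (S) we have $w_n(t)=\mathbf EG_n(t/\mathbf e)$. So (7) also holds for $w_n$. The bounds on $\Psi$, together with (H2), give
$$R_n(e^{L_n+y})\le C\min\big(e^{(\theta-\eta)y},e^{(\theta+2\eta)y}\big).\tag{11}$$
On the other hand, $w_n(t)\ge q/2$ for $t>e^{L_n}$, and $\mathbf P(N\ge2)>0$. Hence $R_n(e^{L_n+y})\ge c$ for $y\ge C$. This proves $\ell_n=L_n+O(1)$ and the claims about $\rho_n$. Since $R_n$ is nonincreasing in $n$, $\ell_n$ is nondecreasing.

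We have $y^s=\gamma(s)\int e^{-sx}\varphi(e^xy)\,dx$ and $1-\varphi(\bigoplus y_i)=\prod(1-\varphi(y_i))$. Therefore
$$\sum y_i^s-\Big(\bigoplus y_i\Big)^s=\gamma(s)\int e^{-sx}\,\Psi\big((\varphi(e^xy_i))_i\big)\,dx.$$
In (S) this holds first for $0<\operatorname{Re}s<1$, and then for $0<\operatorname{Re}s<2$ by analytic continuation. Take $y_i=A_iY_n^{(i)}$ and average. Since $\Psi$ is affine in each variable,
$$F_n(z)=\gamma(\theta-z)\int e^{(z-\theta)x}R_n(e^x)\,dx.$$
This gives (10). ∎

**Lemma 4.** *We have $\sup h_n\le CU_n/\ell_n$ and $c\,\ell_n\phi_n\le U_n\le C\ell_n^2\phi_n$.*

*Proof.* Write $L=L_n$. Since $Z_n\ge\max_iA_iY_n^{(i)}$,
$$\mathbf P(rZ_n>1)\ge\mathbf E\sum_iG_n(rA_i)-\mathbf E\,\Psi\big((G_n(rA_i))_i\big).$$
The last expectation satisfies the bound (11), by the same proof. Also
$$\theta e^{-\theta x}\mathbf P(e^xZ_n>1)=h_{n+1}(x)+\Delta_n\kappa_n(x).$$
Using (F1) and $h_{n+1}\le h_n$, we obtain
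$$\mathbf Eh_n(x-S_1)-h_n(x)\le\Delta_n\kappa_n(x)+C_1e^{-\theta L}e^{2\eta(x-L)}=\Theta''(x),$$
where
$$\Theta(x)=\Delta_n\int(y-x)_+\kappa_n(y)\,dy+\frac{C_1}{4\eta^2}e^{-\theta L}e^{2\eta(x-L)}.$$
By (5), the function $Q=J*h_n-\Theta$ is concave.

For $x\in[x_0,L]$, Lemmas 1 and 2 give
$$0\le\Theta(x)\le Ch_n(x_0)e^{-2\eta x}+Ch_n(L)e^{-2\eta(L-x)}\le C\big(e^{-\eta x}+e^{-\eta(L-x)}\big)h_n(x).$$
On the same interval $J*h_n\asymp h_n$, by (5) and (6). So for a large constant $x_1$ we have $h_n\asymp Q$ on $[x_1,L-x_1]$.

On this interval $Q$ is positive and concave. Its maximum is therefore at most twice its average, and at most $L\,Q(L-x_1-1)$. Outside the interval, use (6) and $h_n(x)\le\theta e^{-\theta x}$. We get
$$\sup h_n\le CU_n/L,\qquad\sup h_n\le CLe^{-\theta L}.$$
Evaluating the first bound at $L$ gives the lower bound on $U_n$. Integrating the second over $[0,L]$ gives the upper bound, since $\int_L^\infty h_n\le e^{-\theta L}$. ∎

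## 4. The profile between the two boundaries

Let $g_n(x)=\ell_nh_n(\ell_nx)/U_n$. By Lemma 4 these are uniformly bounded probability densities on $[0,\infty)$, and $g_n(x)\le Ce^{-\theta\ell_n(x-1)}$ for $x\ge1$. Hence, locally uniformly in $\zeta\in\mathbb C$,
$$\frac{m_n(\zeta/\ell_n)}{U_n}=\int_0^1e^{\zeta x}g_n(x)\,dx+o(1).\tag{12}$$
By analyticity, (12) may be differentiated in $\zeta$.

**Proposition 5.** *Let $g(x)=\frac\pi2\sin(\xi x)\mathbf 1_{[0,1]}(x)$ and $\alpha=\pi\sigma^2\xi/4$. Then:*

*(i) $g_n(x)\,dx\to g(x)\,dx$ weakly.*

*(ii) $\Delta_n\sim(\xi/\ell_n)^\nu\phi_n\sim\alpha U_n/\ell_n^2$.*

*(iii) $U_{n+1}\sim U_n$ and $\ell_n\sim an^{1/3}$.*

*(iv) For fixed $y>0$, the integral of $h_n-h_{n+1}$ over $[-y,y]\cup[\ell_n-y,\ell_n+y]$ is $o(\Delta_n)$.*

*Proof.* **Step 1: two sum rules.** Evaluate (4) and its derivative at $0$:
$$U_k-U_{k+1}=\Delta_k+(1-\nu)\phi_k,\qquad m_k'(0)-m_{k+1}'(0)=b_k\Delta_k+(\ell_k+b_k')^{1-\nu}\phi_k.\tag{13}$$
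Since $0\le m_k'(0)\le C\ell_kU_k$, it follows that
$$\sum_{k\ge n}\Delta_k\le U_n,\qquad\sum_{k\ge n}\phi_k\le C\ell_n^\nu U_n.\tag{14}$$

**Step 2: evolution of the sine modes.** Fix $j\ge1$ and $T>0$. Put $\omega=\xi_j/\ell_n$, and let $n\le k\le n+2T\ell_n^2$. Note that
$$\omega\ell_k+\nu\pi/2=j\pi+\omega(\ell_k-\ell_n).$$
Taking imaginary parts in (4), and using (9) and (10), we get
$$\operatorname{Im}m_{k+1}(i\omega)=(1-\sigma^2\omega^2/2)\operatorname{Im}m_k(i\omega)+\epsilon_k,$$
$$|\epsilon_k|\le C\big[\omega^3U_n+\omega\Delta_k+\omega^{\nu+1}\phi_k(1+\ell_k-\ell_n)\big].$$

We claim that the sum of the $|\epsilon_k|$ over this range is $o(U_n)$. The first two terms contribute $O(U_n/\ell_n)$. In the third, the indices with $\ell_k-\ell_n\le\sqrt{\ell_n}$ contribute $O(U_n/\sqrt{\ell_n})$, by (14). There are $O(\ell_n^2)$ other indices, and each satisfies $\phi_k(1+\ell_k-\ell_n)\le CU_ne^{-\theta\sqrt{\ell_n}/2}$. This proves the claim. Uniformly in the range of $k$, therefore,
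$$\operatorname{Im}m_k(i\omega)=e^{-\sigma^2\omega^2(k-n)/2}\operatorname{Im}m_n(i\omega)+o(U_n).\tag{15}$$

**Step 3: proof of (i).** Since $g_n\le C$, (12) gives $\operatorname{Im}m_n(i\xi/\ell_n)\ge c_0U_n$, with $c_0>0$ independent of $T$. By (15) with $j=1$, and since $|m_k(i\omega)|\le U_k$,
$$U_n\ge U_k\ge\big(c_0e^{-\lambda(k-n)/\ell_n^2}-o(1)\big)U_n.$$
Lemma 4 gives $\log U_k\sim-\theta\ell_k$. So $\ell_k\sim\ell_n$ uniformly in the range of Step 2.

Consider pairs $(n,k)$ with $n\to\infty$ and $k-n\sim T\ell_n^2$. Every large $k$ belongs to such a pair: take $n$ maximal with $n+T\ell_n^2\le k$, and use $\ell_{n+1}\sim\ell_n$. Equations (12) and (15) now give
$$\limsup_{k\to\infty}\Big|\int_0^1\sin(\xi_jx)g_k(x)\,dx\Big|\le c_0^{-1}e^{-\sigma^2(\xi_j^2-\xi^2)T/2}.$$
Let $T\to\infty$. Every weak limit of $(g_k)$ is then a bounded probability density on $[0,1]$ that is orthogonal to $\sin(\xi_jx)$ for all $j\ge2$. The functions $\sin(\xi_jx)$, $j\ge1$, form an orthogonal basis of $L^2[0,1]$. So the limit is $g$.

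**Step 4: proof of (ii) and (iii).** For the pairs above, (i) and (15) give $U_k\sim e^{-\lambda T}U_n$. Also $m_n'(0)\sim\bar x\ell_nU_n$, where $\bar x=\int xg(x)\,dx$ equals $1/2$ if $\nu=0$ and $2/\pi$ if $\nu=1$. Summing (13) yields
$$\sum_{i=n}^{k-1}\phi_i\sim\bar x(1-e^{-\lambda T})\ell_n^\nu U_n,\qquad\sum_{i=n}^{k-1}\Delta_i\sim\big(1-(1-\nu)\bar x\big)(1-e^{-\lambda T})U_n.$$
The first sum lies between $(k-n)\phi_k$ and $(k-n)\phi_n$. Hence
$$\bar x\,\frac{1-e^{-\lambda T}}T\le\liminf\frac{\phi_n\ell_n^{2-\nu}}{U_n}\le\limsup\frac{\phi_n\ell_n^{2-\nu}}{U_n}\le\bar x\,\frac{e^{\lambda T}-1}T.$$
Let $T\to0$, and argue in the same way for the monotone sequence $\Delta_n$. This proves (ii).

By (13), $U_n-U_{n+1}\sim\lambda U_n/\ell_n^2$. Put $s_n=-\theta^{-1}\log U_n$, so that $s_n\sim\ell_n$. Then $s_{n+1}^3-s_n^3\to3\lambda/\theta=a^3$, which proves (iii).

**Step 5: proof of (iv).** Let $\hat g(\zeta)=\int e^{i\zeta x}g(x)\,dx$. For real $\zeta$, (4), (i) and (ii) give
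$$\frac{\ell_n^2}{U_n}(m_n-m_{n+1})\Big(\frac{i\zeta}{\ell_n}\Big)\to\frac{\sigma^2\zeta^2}2\hat g(\zeta)+\alpha+\alpha\Big(\frac{i\zeta}\xi\Big)^\nu e^{i\zeta}=\lambda\hat g(\zeta).$$
The equality follows from $g''=-\xi^2g$ on $(0,1)$ and two integrations by parts.

By Lévy's continuity theorem, the probability density $(h_n-h_{n+1})/(U_n-U_{n+1})$, rescaled by $\ell_n$, converges weakly to $g$. This limit has no atom at $0$ or $1$. Since $U_n-U_{n+1}\asymp\Delta_n$, (iv) follows. ∎

## 5. The two boundary layers

**Lemma 6.** *Fix a sign $\pm$. Suppose that $0\le u(x)\le Ce^{\pm\eta x}$ on $\mathbb R$ and that $e^{\theta x}u(x)$ is nondecreasing. Suppose also that $\mathbf Eu(x-S_1)-u(x)=p(x)$ almost everywhere, where $p$ is a probability density with finite mean. Then $u(x)\sim2|x|/\sigma^2$ as $x\to\pm\infty$.*

*Proof.* The functions $J*u(x)$ and $\int(\pm(x-y))_+p(y)\,dy$ have the same second derivative, and both vanish at $\mp\infty$. So they are equal. Hence $J*u(x)\sim|x|$ at $\pm\infty$, and (5) gives $u(x)\le C(1+|x|)$.

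Let $x_j\to\pm\infty$. By Helly's theorem, a subsequence of $u(x_j+\cdot)/|x_j|$ converges almost everywhere to a bounded function $u_*$. Dominated convergence gives $J*u_*=1$. Since the Fourier transform of $J$ has no zero, Wiener's Tauberian theorem gives $u_*=2/\sigma^2$ almost everywhere. By monotonicity of $e^{\theta x}u(x)$, the convergence then holds at every point, in particular at $0$. ∎

**Lemma 7.** *Let $\varkappa=2/(\gamma_0\sigma^2)$. Then $1-w_n(te^{\ell_n})\to\mathbf Ee^{-\varkappa t^\theta D}$ for every $t>0$, and $b_n'$ converges to a limit $b'$.*

*Proof.* By (7), the sequence $e^{\ell_n}Y_n$ is tight. Suppose that it converges in law to $Y$ along a subsequence. Proposition 5(iv) and $\Delta_n\le C\phi_n$ show that
$$G_n(e^{\ell_n+y})-G_{n+1}(e^{\ell_n+y})\to0\quad\text{in }L^1_{\rm loc}(dy).$$
So $e^{\ell_n}Y_{n+1}$ also converges in law to $Y$. Since $f(y)\sim y$ at $0$, (3) shows that $Y$ has the law of $\bigoplus A_iY^{(i)}$. Thus $w(t)=\mathbf E\varphi(tY)$ satisfies
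$$1-w(t)=\mathbf E\prod_{|u|=k}\big(1-w(te^{-V(u)})\big)\qquad(k\ge1).\tag{16}$$

By (7) and dominated convergence, $\rho_n$ converges almost everywhere along the subsequence to
$$\rho(y)=\gamma_0e^{-\theta y}\,\mathbf E\,\Psi\big((w(e^yA_i))_i\big).$$
By Lemma 3, $\rho$ is a probability density with finite mean.

Put $u(y)=\gamma_0e^{-\theta y}w(e^y)$, so that $u(y)\le Ce^{-\eta y}$. Equation (16) with $k=1$ says that $\mathbf Eu(y-S_1)-u(y)=\rho(y)$. Lemma 6 gives
$$w(t)\sim\varkappa t^\theta\log(1/t)\qquad(t\downarrow0).$$
By (F2), $\min_{|u|=k}V(u)\to\infty$, and the product in (16) converges almost surely to $e^{-\varkappa t^\theta D}$. So $1-w(t)=\mathbf Ee^{-\varkappa t^\theta D}$.

In particular $w$ is continuous, and neither $w$ nor $\rho$ depends on the subsequence. The bound $\rho_n(y)\le Ce^{-\eta|y|}$ gives the convergence of $b_n'$. ∎

**Lemma 8.** *The functions $h_n/\Delta_n$ converge almost everywhere to a function $h$ with $h(x)\sim2x/\sigma^2$ as $x\to\infty$. Moreover $b_n$ converges to a limit $b$.*

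*Proof.* Lemmas 1 and 2 give $G_n(r)\le C\Delta_nr^{\theta+\eta}$. By Helly's theorem, any subsequence has a further subsequence along which $G_n/\Delta_n\to G$ at the continuity points of a nondecreasing, left-continuous function $G$. By Proposition 5(iv), $G_{n+1}/\Delta_n$ has the same limit.

*The limit equation.* The event $\{rZ_n>1\}$ occurs if some term $rA_iY_n^{(i)}$ exceeds $1$. Conversely, if it occurs, then either some term exceeds $1-\varepsilon$ or two terms exceed $\varepsilon/N$. Given $A$, the probability that two terms exceed $\varepsilon/N$ is $O(\Delta_n^2)$.

For almost every $r$, all the $rA_i$ are almost surely continuity points of $G$. For such $r$, letting $n\to\infty$ and then $\varepsilon\to0$ gives
$$\mathbf P(rZ_n>1\mid A)/\Delta_n\to\sum_iG(rA_i).$$
By Lemma 2, the left side is at most $Cr^{\theta+2\eta}\Omega$. So we may take expectations.

Put $\chi(r)=(r-1)_+$ in (S) and $\chi(r)=r\mathbf 1_{r>1}$ in (M). Then $G_{n+1}(r)=\mathbf P(\chi(r)Z_n>1)$, and hence
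$$G(r)=\mathbf E\sum_iG(\chi(r)A_i).\tag{17}$$
This holds for every $r$, because both sides are left-continuous.

Let $h(x)=\theta e^{-\theta x}G(e^x)$. The same limits show that $\kappa_n\to\kappa:=\mathbf Eh(\cdot-S_1)-h$ almost everywhere, with locally uniform bounds. By Lemma 2, $\kappa$ is a probability density and $\int x\kappa_n\to\int x\kappa$. Lemma 6 now gives $h(x)\sim2x/\sigma^2$.

*Uniqueness of the limit.* Let $G$ and $\tilde G$ be two subsequential limits. We have just shown that $G(r)/\tilde G(r)\to1$ as $r\to\infty$. So for $\varepsilon>0$ the function $\Xi=(G-(1+\varepsilon)\tilde G)_+$ vanishes for $r\le1$ and for large $r$. In particular $\Xi(r)\le Cr^\theta$.

By (17), $\Xi(r)\le\mathbf E\sum_i\Xi(\chi(r)A_i)$. Iterate this $k$ times, and use $\chi(r)\le r\mathbf 1_{r>1}$ and (F1):
$$\Xi(r)\le Cr^\theta\,\mathbf P\big(\max_{j<k}S_j<\log r\big)\to0\qquad(k\to\infty).$$
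Thus $G\le\tilde G$, and by symmetry $G=\tilde G$. ∎

## 6. The position of the front

Put $\mu_3=\mathbf ES_1^3$ and
$$v_*=b-b'+\frac{\nu\mu_3}{6\sigma^2}+\frac3{4\theta},\qquad K=\frac{2e^{-\theta v_*}}{\gamma_0\sigma^2}.\tag{18}$$
In model (M), this $K$ is the constant $K'$ of Theorem 4. The resulting factor $e^{-3/4}$ also appears in the Brownian constant of [MS].

**Proposition 9.** $\ell_n=an^{1/3}+v_*+o(1)$.

*Proof.* Put
$$y_n=\ell_n-an^{1/3},\qquad\omega_n=\frac{\xi}{an^{1/3}},\qquad I_n=\operatorname{Im}m_n(i\omega_n).$$
Proposition 5 and (12) give $\omega_ny_n\to0$ and
$$I_n\sim\frac\pi4U_n,\qquad\frac{\operatorname{Re}m_n(i\omega_n)}{I_n}\to\frac\nu\xi,\qquad\frac{\omega_n\Delta_n}{I_n}\sim\frac{\omega_n^{\nu+1}\phi_n}{I_n}\sim\frac{\sigma^2\omega_n^3}{\xi}=\frac{2\theta}{3n}.\tag{19}$$

We expand each term of (4) at $z=i\omega_n$. Since $\omega_n\ell_n+\nu\pi/2=\pi+\omega_ny_n$, equations (9), (10) and Lemmas 7, 8 give
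$$\begin{aligned}\Lambda(i\omega_n)&=1-\sigma^2\omega_n^2/2-i\mu_3\omega_n^3/6+O(n^{-4/3}),\\ \operatorname{Im}B_n(i\omega_n)&=\omega_n\Delta_n\,(b+o(1)),\\ \operatorname{Im}F_n(i\omega_n)&=-\omega_n^{\nu+1}\phi_n\,\big((1+o(1))y_n+b'+o(1)\big).\end{aligned}$$

We must also account for the change of frequency, $\omega_{n+1}-\omega_n\sim-\omega_n/(3n)$. By the derivative of (12),
$$\begin{aligned}I_{n+1}-\operatorname{Im}m_{n+1}(i\omega_n)&=-\frac{U_n}{3n}\Big(\int_0^1\xi x\cos(\xi x)g(x)\,dx+o(1)\Big)\\&=\frac{1-2\nu+o(1)}{6n}\,I_n,\end{aligned}$$
because the integral equals $-\frac\pi8\cos2\xi$.

These expansions show that $I_{n+1}/I_n-1=O(n^{-2/3})$. Taking logarithms therefore costs $o(1/n)$, and
$$\log\frac{I_{n+1}}{I_n}=-\frac{\sigma^2\omega_n^2}2+\frac{1-2\nu}{6n}+\frac{2\theta}{3n}\Big((1+o(1))y_n+b'-b-\frac{\nu\mu_3}{6\sigma^2}+o(1)\Big).\tag{20}$$

Define $v_n$ by
$$I_n=\sigma^{-2}\xi^{\nu-1}(an^{1/3})^{2-\nu}\,e^{-\theta(an^{1/3}+v_n)}.$$
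By (19) and $\phi_n=e^{-\theta\ell_n}$, we have $v_n=y_n+o(1)$. Also
$$\theta a\big((n+1)^{1/3}-n^{1/3}\big)=\sigma^2\omega_n^2/2+O(n^{-5/3}).$$
So the left side of (20) equals
$$\frac{2-\nu}{3n}-\frac{\sigma^2\omega_n^2}2-\theta(v_{n+1}-v_n)+o(1/n).$$
Comparing the two expressions gives
$$v_{n+1}-v_n=-\frac2{3n}\big((1+o(1))(v_n-v_*)+o(1)\big).$$
Hence $|v_{n+1}-v_*|\le(1-\frac1{2n})|v_n-v_*|+o(1/n)$. Since $\sum1/n=\infty$, this forces $v_n\to v_*$. ∎

Combining Lemma 7 with Proposition 9, we obtain in both models
$$\mathbf E\big[1-\varphi(te^{an^{1/3}}Y_n)\big]\to\mathbf Ee^{-Kt^\theta D}\qquad(t>0).\tag{21}$$

## 7. Proofs of the theorems

### Proof of Theorem 1

We work in model (S). Fix $k$. Since $f(y)\sim y$ at $0$, almost surely
$$\beta_n=(1+o(1))\sum_{|u|=k}e^{-V(u)}\beta_{n-k}^{(u)}.$$
Condition on the first $k$ generations, apply (21) in each subtree, and use the decomposition of $D$ in (F2). This gives
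$$\mathbf E\big[H\exp(-te^{an^{1/3}}\beta_n)\big]\to\mathbf E\big[He^{-Kt^\theta D}\big]\tag{22}$$
for every bounded function $H$ of the first $k$ generations. By approximation in $L^1$, (22) holds for every bounded function $H$ of the environment. This is the joint convergence in (b).

If $\theta=1$, expanding the square and using (22) gives
$$\mathbf E\big[\big(\exp(-e^{an^{1/3}}\beta_n)-e^{-KD}\big)^2\big]\to0.$$
This is the convergence in probability in (a).

It remains to treat the means. If $\theta=1$, Proposition 5(ii) gives $\mathbf E\beta_n=U_n\sim\frac4{\pi\sigma^2}\ell_ne^{-\ell_n}$. If $\theta<1$, Lemma 8, (6) and dominated convergence give
$$\mathbf E\beta_n=\frac1\theta\int e^{-(1-\theta)x}h_n(x)\,dx\sim\frac{e^{-\theta\ell_n}}\theta\int e^{-(1-\theta)x}h(x)\,dx.$$
Proposition 9 completes the proof in both cases. ∎

### Proof of Theorem 2

The walk is recurrent, since $\beta_n\to0$. Let $\tau_k$ be the time of its $k$-th step from $e^*$ to $e$, with $\tau_0=0$. These times cut the path into excursions, which are i.i.d. under $P^{\mathcal E}$.

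Let $\mathcal K_n$ be the index of the first excursion that reaches generation $n$. Then $\tau_{\mathcal K_n-1}\le T_n\le\tau_{\mathcal K_n}$ and $P^{\mathcal E}(\mathcal K_n>k)=(1-\beta_n)^k$. By (22), under $\mathbb P^*$ and jointly with the environment,
$$e^{-an^{1/3}}\mathcal K_n\Rightarrow\big(\mathbf e/(KD)\big)^{1/\theta}.\tag{23}$$
If $\theta=1$, Theorem 1(a) shows that the quenched laws also converge, in $\mathbf P^*$-probability.

Suppose $\theta<1$. By (F1) and (F3),
$$\mathbf E[\Sigma;\inf V\ge-y]\le\sum_k\mathbf E\big[e^{-(1-\theta)S_k};\min_{j\le k}S_j\ge-y\big]<\infty.$$
Since $\inf V>-\infty$ by (F2), $\Sigma$ is finite. The quenched mean length of an excursion is $2\Sigma$. The law of large numbers gives $T_n/\mathcal K_n\to2\Sigma$.

Suppose $\theta=1$. The quenched mean number of visits to $e$ per excursion is $1+\sum_{|u|=1}e^{-V(u)}$. So (F4), the law of large numbers and inversion give $\tau_k/(k\log k)\to4D/\sigma^2$ in $\mathbb P^*$-probability. By monotonicity, $\tau_{\lfloor xk\rfloor}/(k\log k)\to4Dx/\sigma^2$ in probability, locally uniformly in $x>0$. With (23), this gives
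$$\frac{T_n}{an^{1/3}\mathcal K_n}\to\frac{4D}{\sigma^2}\quad\text{in }\mathbb P^*\text{-probability}.$$

In both cases, (23) now shows that $T_n/\big((an^{1/3})^\nu e^{an^{1/3}}\big)$ has the stated limit. Call it $\mathcal T$. For $x\in\mathbb R$, take
$$n=\big\lceil a^{-3}(\log t-\nu\log\log t+x)^3\big\rceil.$$
Then $(an^{1/3})^\nu e^{an^{1/3}}\sim te^x$. The probability of $\{X_t^*\ge n\}=\{T_n\le t\}$ therefore tends to that of $\{-\log\mathcal T\ge x\}$. This is the claim about $X_t^*$. ∎

### Proof of Theorem 3

Let $\beta_n^s=1-E^{\mathcal E}(1-s)^{\mathscr L_n}$. Mark each visit to generation $n$ independently with probability $s$. Then $\beta_n^s$ is the probability that a mark occurs before the walk hits $e^*$. First-step analysis shows that $\beta_n^s$ satisfies the recursion (3) of model (S), with a different initial value. That value satisfies $s\le\beta_0^s\le s(1+\sum A_i)$. In particular $\mathbf E\beta_j^s\le2s$ for all $j$.

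*A comparison principle.* For $c\ge1$, write $Y\preceq_cY'$ if
$$1-\mathbf Ee^{-tY}\le c\,(1-\mathbf Ee^{-tY'})\quad\text{for all }t\ge0.$$
This implies $\mathbf EY\le c\,\mathbf EY'$.

Both steps of the recursion preserve this relation. For the weighted sum, the function $\Phi(p)=1-\prod(1-p_i)$ is nondecreasing and satisfies $\Phi(p/c)\ge\Phi(p)/c$. For $f$, we have $e^{-tf(y)}=\mathbf Ee^{-y\mathcal P_t}$, where $\mathcal P_t$ is a sum of a Poisson($t$) number of independent standard exponentials.

*Comparison with shifted conductances.* Fix $x>0$ and $\varepsilon\in(0,1)$, and put
$$s=s_n=e^{-xn^{2/9}},\qquad k_\pm=\big\lfloor(1\pm\varepsilon)(x/a)^3n^{2/3}\big\rfloor.$$
By Theorem 1, $\mathbf E\beta_{k_+}\le s$ for large $n$. Jensen's inequality then gives $\beta_{k_+}\preceq_1\beta_0^s$.

For the other direction, let $p_*$ be the survival probability of $\mathbb T$. Fix $j$ such that generation $j$ is nonempty with probability at most $(1+\varepsilon)p_*$. Then
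$$1-\mathbf Ee^{-t\beta_j^s}\le\min\big(2st,(1+\varepsilon)p_*\big).$$
Choose $t_0$ with $1-\mathbf Ee^{-t_0KD}>p_*/(1+\varepsilon)$, and put $t_n=t_0\exp(ak_-^{1/3})$. By (21) and concavity in $t$, for large $n$,
$$1-\mathbf Ee^{-t\beta_{k_-}}\ge\min(t/t_n,1)\,\frac{p_*}{1+\varepsilon}\qquad(t\ge0).$$
Since $s_nt_n\to0$, we get $\beta_j^s\preceq_{(1+\varepsilon)^2}\beta_{k_-}$. The comparison principle now gives, for all $m\ge j$,
$$\beta_{m+k_+}\preceq_1\beta_m^s\preceq_{(1+\varepsilon)^2}\beta_{m-j+k_-}.$$

*Conclusion.* Put $\vartheta=e^{-x^3/(3a^2)}$, and note that
$$a(n+k_\pm)^{1/3}-an^{1/3}\to(1\pm\varepsilon)\frac{x^3}{3a^2}.$$
Apply Theorem 1(a) and let $\varepsilon\to0$. We obtain $\mathbf E\beta_n^{s_n}/\mathbf E\beta_n\to\vartheta$, and $e^{an^{1/3}}\beta_{n-k}^{s_n}\Rightarrow\vartheta KD$ for each fixed $k$. The argument in the proof of Theorem 1 upgrades the latter to convergence in probability. Hence $\beta_n^{s_n}/\beta_n\to\vartheta$ in $\mathbf P^*$-probability.

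These two ratios are the annealed and quenched means of $1-(1-s_n)^{\mathscr L_n}$ given $\mathscr L_n>0$. This function tends uniformly to $0$ on $\{\log\mathscr L_n\le(x-\varepsilon)n^{2/9}\}$, and uniformly to $1$ on $\{\log\mathscr L_n\ge(x+\varepsilon)n^{2/9}\}$. Since $\vartheta$ is continuous in $x$, the conditional probability of $\{\log\mathscr L_n>xn^{2/9}\}$ tends to $e^{-x^3/(3a^2)}$ in both senses. ∎

### Proof of Theorem 4

We work in model (M). The first assertion is (21) with $t=e^x$.

For the second, put $P_n(x)=\mathbf P(M_n\le x)$. Let $\underline u(x)$ and $\overline u(x)$ be the lower and upper limits of $\theta e^{-\theta x}P_n(x)/\Delta_n$. For every $\varepsilon>0$,
$$G_n(e^x)\le P_n(x)\le G_n(e^{x+\varepsilon}).$$
By Lemma 8, both $\underline u$ and $\overline u$ are therefore locally bounded and asymptotic to $2x/\sigma^2$. Both vanish for $x<0$.

For $x\ge0$,
$$P_{n+1}(x)=\mathbf E\Big[1-\prod_i\big(1-P_n(x+\log A_i)\big)\Big].$$
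We have $\Delta_{n+1}\sim\Delta_n$ by Proposition 5, and $P_n(y)\le C\Delta_ne^{(\theta+\eta)y}$ by Lemmas 1 and 2. Fatou's lemma, applied in both directions, gives
$$\overline u(x)\le\mathbf E\,\overline u(x-S_1),\qquad\underline u(x)\ge\mathbf E\,\underline u(x-S_1)\qquad(x\ge0).$$

Let $u_0=2\mathcal R/\sigma^2$. By (F3), the functions $(\overline u-(1+\varepsilon)u_0)_+$ and $((1-\varepsilon)u_0-\underline u)_+$ are bounded. They are subharmonic for the walk $x-S_j$ killed on entering $(-\infty,0)$. This walk is killed almost surely, so both functions vanish.

Thus $\underline u=\overline u=u_0$. Since $\Delta_n\sim e^{-\theta\ell_n}$ and $\gamma_0=\theta$, Proposition 9 gives
$$P_n(x)\sim\frac{2}{\theta\sigma^2}\,\mathcal R(x)\,e^{\theta(x-\ell_n)}\sim K'\,\mathcal R(x)\,e^{\theta(x-a_0n^{1/3})}.\qquad∎$$

## References

[Aï] E. Aïdékon, Convergence in law of the minimum of a branching random walk, *Ann. Probab.* 41 (2013).

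[BBD] J. Berestycki, É. Brunet, B. Derrida, A new approach to computing the asymptotics of the position of Fisher–KPP fronts, *EPL* 122 (2018).

[BBS] J. Berestycki, N. Berestycki, J. Schweinsberg, Critical branching Brownian motion with absorption: survival probability, *Probab. Theory Related Fields* 160 (2014).

[Bi] J. D. Biggins, Martingale convergence in the branching random walk, *J. Appl. Probab.* 14 (1977).

[BK1] J. D. Biggins, A. E. Kyprianou, Measure change in multitype branching, *Adv. Appl. Probab.* 36 (2004).

[BK2] J. D. Biggins, A. E. Kyprianou, Fixed points of the smoothing transform: the boundary case, *Electron. J. Probab.* 10 (2005).

[Bu] D. Buraczewski, On invariant measures of stochastic recursions in a critical case, *Ann. Appl. Probab.* 17 (2007).

[DL] R. Durrett, T. Liggett, Fixed points of the smoothing transformation, *Z. Wahrsch. Verw. Gebiete* 64 (1983).

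[DS] B. Derrida, D. Simon, The survival probability of a branching random walk in presence of an absorbing wall, *EPL* 78 (2007).

[FHS] G. Faraud, Y. Hu, Z. Shi, Almost sure convergence for stochastically biased random walks on trees, *Probab. Theory Related Fields* 154 (2012); arXiv:1003.5505.

[FZ] M. Fang, O. Zeitouni, Consistent minimal displacement of branching random walks, *Electron. Commun. Probab.* 15 (2010).

[HS1] Y. Hu, Z. Shi, Slow movement of random walk in random environment on a regular tree, *Ann. Probab.* 35 (2007).

[HS2] Y. Hu, Z. Shi, The slow regime of randomly biased walks on trees, *Ann. Probab.* 44 (2016); arXiv:1501.07700.

[Ka] A. Kagan, Local times in critical generations of a random walk in random environment on trees, arXiv preprint (2024).

[Ke] H. Kesten, Branching Brownian motion with absorption, *Stochastic Process. Appl.* 7 (1978).

[LP] R. Lyons, R. Pemantle, Random walk in a random environment and first-passage percolation on trees, *Ann. Probab.* 20 (1992).

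[Ma] B. Mallein, Necessary and sufficient conditions for the convergence of the consistent maximal displacement of the branching random walk, *Braz. J. Probab. Stat.* 33 (2019).

[MS] P. Maillard, J. Schweinsberg, Yaglom-type limit theorems for branching Brownian motion with absorption, *Ann. H. Lebesgue* 5 (2022); arXiv:2010.16133.

[Pe] R. Pemantle, Phase transition in reinforced random walk and RWRE on trees, *Ann. Probab.* 16 (1988).

[Rob] M. I. Roberts, Fine asymptotics for the consistent maximal displacement of branching Brownian motion, *Electron. J. Probab.* 20 (2015); arXiv:1210.0250.

[Rou] P. Rousselin, Conductance of a subdiffusive random weighted tree, *ALEA* 20 (2023); arXiv:1905.00821.

[Sl] R. S. Slack, A branching process with mean one and possibly infinite variance, *Z. Wahrsch. Verw. Gebiete* 9 (1968).
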